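\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\trans}{{}^{t}\!}
\newcommand{\pairing}[2]{\langle #1,#2\rangle}

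\title[A superlinear bound for real sums-of-squares formulas]
{Rectangular Hurwitz--Radon numbers and a superlinear lower bound for real sums-of-squares formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study identities that express the product of a sum of $r$ squares and a sum of $s$ squares as a sum of $n$ squares of real bilinear forms. We prove that $n\geq\frac12(rs)^{3/5}$. For $r=s$ this gives $n\geq \frac12 r^{6/5}$, and settles in the negative the question of whether a linear number of squares suffices in Hurwitz's problem over the reals. The best earlier bound was $(2-o(1))r$, and a superlinear bound was known only for integer coefficients. The proof follows the sign of transposition through the tensor cube of the identity. As a consequence, the two Hurwitz--Radon numbers of Kannaka and Tojo, which agree for $\so(N,N)$, have rectangular analogues of different orders of magnitude.
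\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{sums-of-squares formula of size $[r,s,n]$} over a commutative ring is an identity
\begin{equation}\label{eq:formula}
(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=f_1(x,y)^2+\cdots+f_n(x,y)^2
\end{equation}
in which the $f_i$ are bilinear forms over that ring. The least $n$ for which such a formula exists over $\R$ is denoted by $r*s$. These formulas are tied to normed division algebras (Hurwitz~\cite{Hurwitz98}), vector fields on spheres (Adams~\cite{Adams}), immersions of projective spaces (James~\cite{James}), and arithmetic circuits (Hrube\v{s}--Wigderson--Yehudayoff~\cite{HWY11}).

We show that $r*r$ exceeds every linear function of $r$ by a power of $r$.

\subsection{An illustrative case}
The content of our results (Theorems~\ref{thm:trace} to~\ref{thm:rectangular} in Section~\ref{section:main}) is easiest to see when $r=s$.

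\begin{theorem}[Proved in Section~\ref{section:proof}]\label{thm:square}
For every $r\geq1$,
\[
r*r\geq\tfrac12\,r^{6/5}.
\]
Moreover, $r*r>2r$ for every $r\geq153$.
\end{theorem}

The real numbers, complex numbers, quaternions and octonions give $r*r=r$ for $r=1,2,4,8$. By Theorem~\ref{thm:square}, this list remains finite if the equality $r*r=r$ is relaxed to $r*r\leq Cr$, however large the constant $C$.

\subsection{Background and earlier work}
Hurwitz~\cite{Hurwitz98} asked in 1898 for which sizes a formula \eqref{eq:formula} exists. Shapiro's book \cite{Shapiro} is the standard reference. The case $n=s$ was solved by Hurwitz~\cite{Hurwitz22} and Radon~\cite{Radon}: a formula of size $[r,s,s]$ exists exactly when $r\leq\rho(s)$, where $\rho(2^{4a+b}m)=8a+2^b$ for odd $m$ and $0\leq b\leq3$. Adding such formulas together gives $r*r=O(r^2/\log r)$.

The known general lower bounds are topological. A real formula defines a bilinear map $f\colon\R^r\times\R^s\to\R^n$ which is \emph{nonsingular}, that is, $f(x,y)\neq0$ whenever $x,y\neq0$. Obstructions to nonsingular maps go back to Hopf~\cite{Hopf} and Stiefel~\cite{Stiefel}, and the work of James~\cite{James} and Lam~\cite{Lam} gives $r*r\geq(2-o(1))r$ (see the account in \cite{HWY11}). However, multiplication of polynomials is a nonsingular bilinear map $\R^r\times\R^s\to\R^{r+s-1}$. No obstruction to nonsingularity can therefore prove even $r*r\geq2r$. This leaves the following problem.

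\begin{problem}[see \cite{HWY11,Hrubes16}]\label{problem:linear}
Is $r*r=O(r)$? If not, is there an $\varepsilon>0$ such that $r*r\geq r^{1+\varepsilon}$ for all large $r$?
\end{problem}

Theorem~\ref{thm:square} answers both parts of Problem~\ref{problem:linear}.

The closest earlier result is due to Hrube\v{s}, Wigderson and Yehudayoff~\cite{HWY13}. They proved that a formula of size $[r,r,n]$ over $\Z$ requires $n\geq cr^{6/5}$ for some $c>0$. An integer formula sends each pair of basis vectors to a basis vector up to sign, and their proof uses this combinatorial structure, which is absent over $\R$ and already over $\Q$. We reach the same exponent by a different argument. Hrube\v{s}~\cite{Hrubes16} proposed a conjecture on anticommuting matrices as a route to superlinear bounds. To our knowledge, no superlinear bound had been proved over any field.

Over $\C$, Hrube\v{s}~\cite{Hrubes24} constructed formulas with $O(r^{1.62})$ squares, and a lower bound $r^{1+\varepsilon}$ would imply an exponential lower bound for noncommutative circuits computing the permanent \cite{HWY11}. Our proof uses positivity and gives nothing over $\C$.

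\subsection{Outline of the results and of the method}
Our method has parallels with two ideas in the work of Kannaka and Tojo~\cite{KT} on proper actions. First, they view a formula of size $[r,N,N]$ as a linear family in the $\mathfrak p$-part of a Cartan decomposition $\so(N,N)=\mathfrak k+\mathfrak p$, and they compare the normed condition with the nonsingular one \cite[Sect.~2.3]{KT}. Second, they obtain non-existence from a sign that multiplies under tensor products: if $-1\in SL(2,\R)$ acts as minus the identity in two representations, it acts as the identity in their tensor product \cite[Sect.~3.2]{KT}.

Both ideas have analogues here, although no theorem of \cite{KT} enters our proofs. A formula of size $[r,s,n]$ is a linear family in the $\mathfrak p$-part of $\so(n,s)$. The bracket $[\mathfrak p,\mathfrak p]\subset\mathfrak k$ attaches to it a tensor $\Omega\in\so(r)\otimes\so(s)$, on which transposition of either factor acts by $-1$. This sign disappears in $\Omega^{\otimes2}$ and returns in $\Omega^{\otimes3}$, where it forces the leading term of a certain sum of squares to vanish.

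From this cancellation we bound the norm of $\Omega$ (Theorem~\ref{thm:trace}). A formula with few squares has a large $\Omega$, so we obtain a lower bound for $r*s$ (Theorem~\ref{thm:lower}). It follows that the normed and nonsingular conditions are far apart for rectangular matrices (Theorem~\ref{thm:rectangular}).

\subsection{Organization}
Section~\ref{section:main} states the main theorems and reduces them to Theorem~\ref{thm:trace}. Section~\ref{section:parity} proves an upper bound on the tensor cube, and Section~\ref{section:test} constructs the vectors to which it is applied. Section~\ref{section:proof} combines the two.

\subsection{Notation and conventions}
We put
\[
X=\R^r,\qquad Y=\R^s,\qquad d=rs.
\]
All vector spaces are real and carry their standard inner products. Standard basis vectors are written $e_i$. The indices $i,j,p,u$ run over $\{1,\dots,r\}$, and $k,l,q,v$ run over $\{1,\dots,s\}$. Positive semidefinite operators are understood to be symmetric. Spaces of operators carry the inner product $\tr(\trans ab)$, with norm $\|\cdot\|$.

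For $M\in\End(X\otimes Y)$ we write $M_{ik,jl}=\pairing{e_i\otimes e_k}{M(e_j\otimes e_l)}$. The \emph{partial traces} and the \emph{partial transpose} of $M$ are given by
\[
(\tr_YM)_{ij}=\sum_kM_{ik,jk},\quad
(\tr_XM)_{kl}=\sum_iM_{ik,il},\quad
(M^\Gamma)_{ik,jl}=M_{il,jk}.
\]
Thus $(a\otimes b)^\Gamma=a\otimes\trans b$. The involution $\Gamma$ preserves symmetric operators, and
\begin{equation}\label{eq:gamma}
\tr(M^\Gamma N^\Gamma)=\tr(MN).
\end{equation}

\section{Main results and ideas of the proofs}\label{section:main}

\subsection{Preliminary: the Gram operator of a formula}
We pass from a sum of squares to its Gram matrix, as is usual (see \cite{CLR}).

\begin{definition}\label{def:hurwitz}
A \emph{Hurwitz operator} is a positive semidefinite operator $R$ on $X\otimes Y$ with $R+R^\Gamma=2I$. We associate with it
\[
\Omega:=R-I,\qquad \kappa(R):=\frac{\tr(R^2)}{d}.
\]
\end{definition}

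\begin{lemma}\label{lemma:basic}
Let $R$ be a Hurwitz operator.
\begin{enumerate}[label=$(\roman*)$]
\item\label{item:skew} We have $\Omega\in\so(r)\otimes\so(s)$.
\item\label{item:traces} We have $\tr_YR=sI_X$, $\tr_XR=rI_Y$, $\tr R=d$ and $\|\Omega\|^2=(\kappa(R)-1)d$.
\item\label{item:norm} All eigenvalues of $R$ are at most $\sqrt d$. In particular, $\kappa(R)\leq\sqrt d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equality $\Omega^\Gamma=-\Omega$ says that $\Omega\in\End(X)\otimes\so(s)$. Since $\Omega$ is symmetric, \ref{item:skew} follows. Skew-symmetric matrices have trace zero, which gives \ref{item:traces}.

By \ref{item:skew}, $\|R^{1/2}(x\otimes y)\|=\|x\|\|y\|$ for all $x\in X$ and $y\in Y$. Let $w=\sum_{t=1}^{m}c_t\,x_t\otimes y_t$ be a singular value decomposition of $w\in X\otimes Y$, where $m=\min(r,s)$. Then $\|R^{1/2}w\|\leq\sum_t c_t\leq\sqrt m\,\|w\|$. So the eigenvalues of $R$ are at most $m\leq\sqrt d$, and $\tr(R^2)\leq\sqrt d\,\tr R$.
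\end{proof}

\begin{lemma}\label{lemma:gram}
If a real formula of size $[r,s,n]$ exists, then there is a Hurwitz operator $R$ with $\kappa(R)\geq d/n$.
\end{lemma}

\begin{proof}
Put $R_{ik,jl}=\pairing{f(e_i,e_k)}{f(e_j,e_l)}$, where $f=(f_1,\dots,f_n)$. This operator is positive semidefinite of rank at most $n$. Polarizing \eqref{eq:formula} in $x$ and in $y$ gives
\[
\pairing{f(x,y)}{f(x',y')}+\pairing{f(x,y')}{f(x',y)}=2\pairing{x}{x'}\pairing{y}{y'},
\]
which means $R+R^\Gamma=2I$. The Cauchy--Schwarz inequality for the nonzero eigenvalues of $R$ gives $d^2=(\tr R)^2\leq n\tr(R^2)$.
\end{proof}

\subsection{A trace inequality for Hurwitz operators}
The bound $\kappa(R)\leq d^{1/2}$ of Lemma~\ref{lemma:basic} is attained by the four normed division algebras. Our central result lowers its exponent. It makes no assumption on the rank of $R$.

\begin{maintheorem}\label{thm:trace}
Every Hurwitz operator $R$ on $\R^r\otimes\R^s$ satisfies
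\[
\kappa(R)\leq2\,(rs)^{2/5}.
\]
As $rs\to\infty$, the constant $2$ may be replaced by $3^{1/5}+o(1)$.
\end{maintheorem}

The proof occupies Sections~\ref{section:parity} to~\ref{section:proof}. Here is its idea, with $\kappa=\kappa(R)$. We divide the six factors of $(X\otimes Y)^{\otimes3}$ into two groups, so that each copy of $R$ joins one group to the other. From the entries of $R^{1/2}$ we build vectors $\xi_p$ in the first group and $\zeta_q$ in the second, and we estimate
\[
E=\sum_{p,q}\pairing{\xi_p\otimes\zeta_q}{R^{\otimes3}(\xi_p\otimes\zeta_q)}
\]
in two ways.

In the expansion of $R^{\otimes3}=(I+\Omega)^{\otimes3}$, the term $\Omega^{\otimes3}$ contributes nothing to $E$, because a tensor product of three skew-symmetric matrices is skew-symmetric. The other terms give $E\leq3\kappa d^2$. On the other hand, $E$ is a squared length for the semidefinite form $R^{\otimes3}$. Pairing with an explicit vector shows that $E$ is at least about $\kappa^6$ when $\kappa$ is large. Hence $\kappa^5$ is at most about $3d^2$.

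Testing a tensor power on entangled vectors is a device from quantum information theory; see for example Hayden--Winter~\cite{HW}. Bounding odd terms by even terms through positivity is similar in spirit to the shadow inequalities of Rains~\cite{Rains}.

\subsection{Application to Hurwitz's problem}

\begin{maintheorem}\label{thm:lower}
If a sums-of-squares formula of size $[r,s,n]$ exists over $\R$, or over any formally real field, then
\[
n\geq\tfrac12\,(rs)^{3/5}.
\]
As $rs\to\infty$, the constant $\frac12$ may be replaced by $3^{-1/5}-o(1)$.
\end{maintheorem}

\begin{proof}[Proof assuming Theorem~\ref{thm:trace}]
Over $\R$, combine Lemma~\ref{lemma:gram} with Theorem~\ref{thm:trace}. In general, a formula of given size is a solution of a finite system of polynomial equations with integer coefficients. A formally real field embeds in a real closed field, so a solution over it gives a solution over $\R$ by Tarski's transfer principle.
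\end{proof}

\subsection{Rectangular Hurwitz--Radon numbers}
Let $n\geq s$. The Lie algebra $\so(n,s)$ acts on $\R^n\oplus\R^s$ and has the Cartan decomposition
\[
\mathfrak k=\so(n)\oplus\so(s),\qquad
\mathfrak p=\left\{\begin{pmatrix}0&L\\ \trans L&0\end{pmatrix}\ \middle|\ L\in M(n,s;\R)\right\}.
\]

\begin{definition}
We let $\rho^{(1)}(n,s)$ and $\rho^{(2)}(n,s)$ be the largest $r$ admitting a linear map $F\colon\R^r\to\mathfrak p$ with the respective property:
\begin{align*}
\rho^{(1)}(n,s)&:\ F(x)^2\text{ acts on $\R^s$ as $\|x\|^2I$ for all }x;\\
\rho^{(2)}(n,s)&:\ F(x)\text{ is injective on $\R^s$ for all }x\neq0.
\end{align*}
\end{definition}

Put $f(x,y)=F(x)y\in\R^n$. The first property says that $f$ is a formula of size $[r,s,n]$, and the second that $f$ is nonsingular. In the first case, the Hurwitz operator of Lemma~\ref{lemma:gram} has
\[
\Omega_{ik,jl}=\tfrac12\pairing{e_k}{[F(e_i),F(e_j)]e_l},
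\]
so $\Omega$ records the $\so(s)$-components of the brackets.

For $n=s=N$ these are the numbers that Kannaka and Tojo attach to the standard representation of $\so(N,N)$. Both equal $\rho(N)$ by the theorems of Hurwitz, Radon and Adams, and \cite[Thm.~B]{KT} extends the equality $\rho^{(1)}=\rho^{(2)}$ to almost all classical Lie algebras. In the rectangular setting the equality fails by a power of the dimension.

\begin{maintheorem}\label{thm:rectangular}
For all $n\geq s\geq1$,
\[
\rho^{(1)}(n,s)\leq\frac{(2n)^{5/3}}{s}.
\]
In particular, $\rho^{(1)}(2s,s)<11\,s^{2/3}$, whereas $\rho^{(2)}(2s,s)>s$.
\end{maintheorem}

\begin{proof}[Proof assuming Theorem~\ref{thm:trace}]
The first inequality is a rearrangement of Theorem~\ref{thm:lower}, and $4^{5/3}<11$. Multiplication of polynomials gives $\rho^{(2)}(n,s)\geq n-s+1$.
\end{proof}

\subsection{Questions}
Our results do not determine the order of growth of $r*r$, which now lies between $r^{6/5}$ and $r^2/\log r$.

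\begin{question}
What is the infimum of the exponents $\theta$ such that $\kappa(R)=O((rs)^\theta)$ for all Hurwitz operators? If it is $0$, then $r*r=r^{2-o(1)}$.
\end{question}

\begin{question}
We have $\rho^{(1)}(s,s)=O(\log s)$. Is $\rho^{(1)}(2s,s)=s^{o(1)}$?
\end{question}

\section{Parity in the tensor cube}\label{section:parity}

From here on we work in the following setting.

\begin{setting}\label{setting:cube}
Let $R$ be a Hurwitz operator on $X\otimes Y$, and put $\kappa=\kappa(R)$. For $\mu=1,2,3$, let $X_\mu$ and $Y_\mu$ be copies of $X$ and $Y$. The operator $R^{\otimes3}$ acts on
\[
H=(X_1\otimes Y_1)\otimes(X_2\otimes Y_2)\otimes(X_3\otimes Y_3).
\]
By reordering the factors we identify $H$ with $H'\otimes H''$, where
\[
H'=Y_1\otimes X_2\otimes Y_3,\qquad H''=X_1\otimes Y_2\otimes X_3.
\]
\end{setting}

We call a positive semidefinite operator on $H'$ or $H''$ \emph{balanced} if its partial trace over any two of the three factors is $sI_X$ or $rI_Y$, according as the remaining factor is a copy of $X$ or of $Y$. A balanced operator has trace $d$.

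\begin{proposition}\label{prop:upper}
If $S\in\End(H')$ and $T\in\End(H'')$ are balanced, then
\[
\tr\bigl((S\otimes T)R^{\otimes3}\bigr)\leq(3\kappa-2)d^2.
\]
\end{proposition}

For $J\subset\{1,2,3\}$, let $\Omega_J$ be the operator on $H$ which acts as $\Omega$ on $X_\mu\otimes Y_\mu$ for $\mu\in J$, and as the identity for $\mu\notin J$. Then $R^{\otimes3}=\sum_J\Omega_J$. We estimate the numbers
\[
E_J:=\tr\bigl((S\otimes T)\Omega_J\bigr)
\]
in two lemmas.

By Lemma~\ref{lemma:basic}, there is a singular value decomposition
\begin{equation}\label{eq:svd}
\Omega=\sum_\alpha\sigma_\alpha\,a_\alpha\otimes b_\alpha,\qquad
\sum_\alpha\sigma_\alpha^2=(\kappa-1)d,
\end{equation}
with orthonormal families $(a_\alpha)$ in $\so(r)$ and $(b_\alpha)$ in $\so(s)$. For each $\mu$, exactly one of $X_\mu$ and $Y_\mu$ is a factor of $H'$. Let $c'_{\mu,\alpha}\in\End(H')$ act on that factor by $a_\alpha$ or $b_\alpha$, whichever applies, and as the identity on the other two factors. Define $c''_{\mu,\alpha}\in\End(H'')$ in the same way. Then
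\begin{equation}\label{eq:split}
\Omega_{\{\mu\}}=\sum_\alpha\sigma_\alpha\,c'_{\mu,\alpha}\otimes c''_{\mu,\alpha},
\qquad \Omega_J=\prod_{\mu\in J}\Omega_{\{\mu\}}.
\end{equation}

\begin{lemma}\label{lemma:odd}
If $|J|$ is odd, then $E_J=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:split}, $\Omega_J$ is a linear combination of operators $c'\otimes c''$ in which $c'$ is a product of $|J|$ commuting skew-symmetric operators. Hence $\trans c'=(-1)^{|J|}c'=-c'$. Since $S$ is symmetric, $\tr(Sc')=0$.
\end{proof}

\begin{lemma}\label{lemma:even}
If $|J|=2$, then $|E_J|\leq(\kappa-1)d^2$.
\end{lemma}

\begin{proof}
Let $J=\{\mu,\nu\}$. By \eqref{eq:split},
\[
E_J=\sum_{\alpha,\beta}\sigma_\alpha\sigma_\beta P_{\alpha\beta}Q_{\alpha\beta},
\]
where
\[
P_{\alpha\beta}=\tr(S\,c'_{\mu,\alpha}c'_{\nu,\beta}),\qquad
Q_{\alpha\beta}=\tr(T\,c''_{\mu,\alpha}c''_{\nu,\beta}).
\]
Put $m'_\mu=s$ if the $\mu$th factor of $H'$ is a copy of $X$, and $m'_\mu=r$ otherwise. Define $m''_\mu$ likewise from $H''$. Then $m'_\mu m''_\mu=d$ for every $\mu$.

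Fix $\alpha$ and a real unit vector $(\theta_\beta)$. Put $c=c'_{\mu,\alpha}$ and $\tilde c=\sum_\beta\theta_\beta c'_{\nu,\beta}$. Each of $c$ and $\tilde c$ acts on a single factor, by a matrix of norm one. Since $S$ is positive semidefinite and balanced, the Cauchy--Schwarz inequality gives
\[
\Bigl(\sum_\beta\theta_\beta P_{\alpha\beta}\Bigr)^2
=\tr(Sc\tilde c)^2
\leq\tr(S\,c\,\trans c)\,\tr(S\,\trans\tilde c\,\tilde c)=m'_\mu m'_\nu.
\]
Thus $\sum_\beta P_{\alpha\beta}^2\leq m'_\mu m'_\nu$ for every $\alpha$. The same argument gives $\sum_\alpha Q_{\alpha\beta}^2\leq m''_\mu m''_\nu$ for every $\beta$. Therefore
\[
E_J^2\leq
\Bigl(\sum_{\alpha,\beta}\sigma_\alpha^2P_{\alpha\beta}^2\Bigr)
\Bigl(\sum_{\alpha,\beta}\sigma_\beta^2Q_{\alpha\beta}^2\Bigr)
\leq d^2\Bigl(\sum_\alpha\sigma_\alpha^2\Bigr)^2,
\]
and we conclude by \eqref{eq:svd}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
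We have $E_\emptyset=\tr S\,\tr T=d^2$. By Lemmas~\ref{lemma:odd} and~\ref{lemma:even}, $\sum_JE_J\leq d^2+3(\kappa-1)d^2$.
\end{proof}

\section{Test vectors for the tensor cube}\label{section:test}

We keep Setting~\ref{setting:cube} and define four operators on $X\otimes Y$:
\begin{equation}\label{eq:operators}
M=R^{1/2},\qquad A=R^\Gamma=2I-R,\qquad N=AM=MA,\qquad D=N^\Gamma.
\end{equation}
The first three are functions of $R$, so all four are symmetric. This section proves the following inequality.

\begin{proposition}\label{prop:DAD}
We have $|\tr(DAD)|\leq d^2\sqrt{3\kappa-2}$.
\end{proposition}

For $1\leq p\leq r$ and $1\leq q\leq s$, put
\begin{align*}
\xi_p&=\sum_{k_1,i_2,k_3}M_{pk_1,i_2k_3}\;e_{k_1}\otimes e_{i_2}\otimes e_{k_3}\in H',\\
\zeta_q&=\sum_{i_1,k_2,i_3}M_{i_1k_2,i_3q}\;e_{i_1}\otimes e_{k_2}\otimes e_{i_3}\in H'',\\
\eta_{pq}&=\sum_{u,v}(e_p\otimes e_v)\otimes(e_u\otimes e_v)\otimes(e_u\otimes e_q)\in H.
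\end{align*}
In the last line the $\mu$th bracket lies in $X_\mu\otimes Y_\mu$.

\begin{lemma}\label{lemma:test}
These vectors satisfy:
\begin{enumerate}[label=$(\roman*)$]
\item\label{item:xi}
$\sum_{p,q}\pairing{\xi_p\otimes\zeta_q}{R^{\otimes3}(\xi_p\otimes\zeta_q)}\leq(3\kappa-2)d^2$;
\item\label{item:eta}
$\sum_{p,q}\pairing{\eta_{pq}}{R^{\otimes3}\eta_{pq}}=d^2$;
\item\label{item:mixed}
$\sum_{p,q}\pairing{\xi_p\otimes\zeta_q}{R^{\otimes3}\eta_{pq}}=\tr(DAD)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{item:xi}. The sum equals $\tr((S\otimes T)R^{\otimes3})$ for the positive semidefinite operators $S=\sum_p\xi_p\trans\xi_p$ and $T=\sum_q\zeta_q\trans\zeta_q$. A partial trace of $S$ or $T$ over two factors is obtained by contracting three of the four indices of $M$ with the corresponding indices of a second copy of $M$. Since $M\trans M=\trans MM=R$, the result is $\tr_YR$ if the free index belongs to $X$, and $\tr_XR$ if it belongs to $Y$. By Lemma~\ref{lemma:basic}~\ref{item:traces}, $S$ and $T$ are balanced, and Proposition~\ref{prop:upper} applies.

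\ref{item:eta}. The sum equals
\[
\sum_{u,v,u',v'}\Bigl(\sum_pR_{pv',pv}\Bigr)R_{u'v',uv}\Bigl(\sum_qR_{u'q,uq}\Bigr).
\]
The two inner sums are $r\delta_{vv'}$ and $s\delta_{uu'}$. So the total is $rs\tr R=d^2$.

\ref{item:mixed}. The left-hand side is the sum, over all indices, of
\[
M_{pk_1,i_2k_3}\;M_{i_1k_2,i_3q}\;R_{i_1k_1,pv}\;R_{i_2k_2,uv}\;R_{i_3k_3,uq}.
\]
Since $R=A^\Gamma$, the last three factors are
\[
A_{i_1v,pk_1},\qquad A_{i_2v,uk_2},\qquad A_{i_3q,uk_3}.
\]
Summing first over $(p,k_1)$ and over $(i_3,q)$, we get
\begin{align*}
\sum_{p,k_1}A_{i_1v,pk_1}M_{pk_1,i_2k_3}&=N_{i_1v,i_2k_3}=D_{i_1k_3,i_2v},\\
\sum_{i_3,q}M_{i_1k_2,i_3q}A_{i_3q,uk_3}&=N_{i_1k_2,uk_3}=D_{i_1k_3,uk_2}.
\end{align*}
What remains is
\[
\sum_{i_1,k_3}\ \sum_{i_2,v}\ \sum_{u,k_2}
D_{i_1k_3,i_2v}\,A_{i_2v,uk_2}\,D_{i_1k_3,uk_2}=\tr(DA\,\trans D),
\]
and $D$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:DAD}]
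The operator $R^{\otimes3}$ is positive semidefinite. Hence $\sum_{p,q}\pairing{w_{pq}}{R^{\otimes3}w'_{pq}}$ is a positive semidefinite symmetric bilinear form on families of vectors in $H$. Apply the Cauchy--Schwarz inequality to the families $(\xi_p\otimes\zeta_q)$ and $(\eta_{pq})$. By Lemma~\ref{lemma:test}, we obtain $\tr(DAD)^2\leq(3\kappa-2)d^2\cdot d^2$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:trace} and Theorem~\ref{thm:square}}\label{section:proof}

We keep the notation \eqref{eq:operators}. We now bound $|\tr(DAD)|$ from below in terms of $\kappa$. Together with Proposition~\ref{prop:DAD}, this gives the following statement.

\begin{proposition}\label{prop:key}
Put $\varepsilon=4\kappa^{-1}+2d^{1/4}\kappa^{-3/2}$. If $\varepsilon<1$, then
\[
(1-\varepsilon)^4\kappa^5\leq3d^2.
\]
\end{proposition}

\begin{proof}
Put $h=\tr(MA^2)/d\geq0$. By \eqref{eq:gamma},
\[
\tr(DR)=\tr(NA)=hd.
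\]
Since $\tr(DR)=\tr(M\cdot DM)$, the Cauchy--Schwarz inequality gives
\[
(hd)^2\leq\|M\|^2\,\|DM\|^2=d\,\tr(DRD).
\]
The eigenvalues of $M$ lie in $[0,d^{1/4}]$ by Lemma~\ref{lemma:basic}~\ref{item:norm}, and $M$ commutes with $A$. Using \eqref{eq:gamma} again, we find
\[
\tr(D^2)=\tr(M^2A^2)\leq d^{1/4}hd.
\]
As $A=2I-R$, these two estimates give
\[
-\tr(DAD)=\tr(DRD)-2\tr(D^2)\geq d\,h\,(h-2d^{1/4}).
\]
By Proposition~\ref{prop:DAD}, we conclude that
\begin{equation}\label{eq:h}
h\,(h-2d^{1/4})\leq d\sqrt{3\kappa}.
\end{equation}

Next we compare $h$ with $\kappa$. Let $\lambda_1,\lambda_2,\dots$ be the nonzero eigenvalues of $R$, with multiplicity. The weights $\lambda_t/d$ sum to $1$, and
\[
\kappa=\sum_t\frac{\lambda_t}{d}\,\lambda_t,\qquad
h=\sum_t\frac{\lambda_t}{d}\,\phi(\lambda_t),
\]
where
\[
\phi(\lambda)=\lambda^{-1/2}(\lambda-2)^2=\lambda^{3/2}-4\lambda^{1/2}+4\lambda^{-1/2}.
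\]
Each of the functions $\lambda^{3/2}$, $-\lambda^{1/2}$ and $\lambda^{-1/2}$ is convex on $(0,\infty)$. By Jensen's inequality, $h\geq\phi(\kappa)\geq(1-4/\kappa)\kappa^{3/2}$. Therefore
\[
h\geq h-2d^{1/4}\geq(1-\varepsilon)\kappa^{3/2}>0.
\]
Now \eqref{eq:h} gives $(1-\varepsilon)^2\kappa^3\leq d\sqrt{3\kappa}$, and squaring proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Suppose that $\kappa>2d^{2/5}$. Since $\kappa\leq d^{1/2}$ by Lemma~\ref{lemma:basic}~\ref{item:norm}, we have $d>2^{10}$, and hence $\kappa>2^5$. Moreover, $d^{1/4}<(\kappa/2)^{5/8}$, so
\[
\varepsilon<4\kappa^{-1}+2^{3/8}\kappa^{-7/8}<\tfrac18+\tfrac1{16}<\tfrac14.
\]
It follows that $(1-\varepsilon)^4\kappa^5>(3/4)^4\cdot32\,d^2>3d^2$, which contradicts Proposition~\ref{prop:key}. Thus $\kappa\leq2d^{2/5}$.

For the asymptotic statement we may assume $\kappa\geq d^{2/5}$. Then $\varepsilon\leq4d^{-2/5}+2d^{-7/20}$, which tends to $0$ as $d\to\infty$. Proposition~\ref{prop:key} gives $\kappa\leq(3^{1/5}+o(1))d^{2/5}$.
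\end{proof}

This also completes the proofs of Theorems~\ref{thm:lower} and~\ref{thm:rectangular}.

\begin{proof}[Proof of Theorem~\ref{thm:square}]
The first assertion is Theorem~\ref{thm:lower} with $s=r$.

For the second, let $r\geq153$ and suppose that $r*r\leq2r$. Lemma~\ref{lemma:gram} provides a Hurwitz operator with $\kappa\geq r/2>76$. Then $d=r^2\leq4\kappa^2$, so $\varepsilon\leq(4+2\sqrt2)/\kappa<7/\kappa<1$. Bernoulli's inequality and Proposition~\ref{prop:key} give
\[
\Bigl(1-\frac{28}{\kappa}\Bigr)\kappa^5\leq(1-\varepsilon)^4\kappa^5\leq3d^2\leq48\kappa^4.
\]
Hence $\kappa\leq76$, a contradiction.
\end{proof}

\end{document}
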